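\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbb H^3}
\newcommand{\E}{\mathbb E}
\newcommand{\Ps}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dist}{dist}

\title[Curve Graphs, Volume, and a CLT]{Curve Graphs, Renormalized Volume, and a Central Limit Theorem for Random 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S$ be a closed surface of genus at least two. We show that the mixed second differences of the renormalized volume of a quasi-Fuchsian manifold decay exponentially in the curve graph distance between its two conformal boundaries. Let $(Z_n)$ be a finitely supported generating random walk on the mapping class group of $S$. From this decay we deduce that the hyperbolic volume of the mapping torus of $Z_n$, centered and divided by $\sqrt n$, converges in law to a non-degenerate Gaussian. The same holds for the random Heegaard splittings of Dunfield and Thurston, whose volumes differ from those of the mapping tori by a tight error.
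\end{abstract}

\tableofcontents

\section{Introduction}

Let $S$ be a closed oriented surface of genus at least two, $G$ its mapping class group, and $H$ a handlebody bounded by $S$. An element $\varphi\in G$ defines two closed 3-manifolds: its mapping torus $M_\varphi$ and the Heegaard splitting $N_\varphi=H\cup_\varphi H$. We write $\vol$ for hyperbolic volume, and set it equal to $0$ on closed manifolds which are not hyperbolic. Given a finitely supported probability measure $\mu$ on $G$, take independent elements $g_i$ of law $\mu$ and put $Z_n=g_1\cdots g_n$.

Dunfield and Thurston \cite{DT} introduced $N_{Z_n}$ as a model of a random 3-manifold and conjectured that its expected volume grows linearly. Viaggi \cite{Vi} proved a law of large numbers for the volume in both models. To our knowledge, neither the size nor the law of the fluctuations has been determined. We determine both.

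\begin{theorem}\label{main}
Assume that the semigroup generated by $\Supp(\mu)$ is a nonelementary subgroup of $G$. There are $v,\sigma,c>0$ with the following properties.
\begin{enumerate}
\item The ratio $(\vol(M_{Z_n})-nv)/\sqrt n$ converges in law to the Gaussian $\mathcal N(0,\sigma^2)$. Moreover
\[
\E\vol(M_{Z_n})=nv+O(e^{-cn}),\qquad \Var\vol(M_{Z_n})=n\sigma^2+O(e^{-cn}),
\]
and almost surely $\limsup\,(\vol(M_{Z_n})-nv)/\sqrt{2n\log\log n}=\sigma$.
\item If the subgroup is $G$ itself, then the sequence $\vol(N_{Z_n})-\vol(M_{Z_n})$ is tight. In particular $(\vol(N_{Z_n})-nv)/\sqrt n$ also converges in law to $\mathcal N(0,\sigma^2)$.
\end{enumerate}
\end{theorem}

The closest earlier results are the following.
\begin{itemize}
\item Brock \cite{Br} compared volumes with distances in the pants graph, up to multiplicative constants. Maher \cite{Ma} proved that $N_{Z_n}$ is hyperbolic with probability tending to one.
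\item Rivin \cite{Ri} investigated the distribution of volumes of random mapping tori, in part experimentally.
\item Viaggi \cite{Vi} showed that both volumes are $nv+o(n)$, with the same $v$. His proof uses renormalized volume and the work of Kojima--McShane \cite{KM} and Brock--Bromberg \cite{BB2}.
\item Masai \cite{Mas} used renormalized volume to build a distance on Teichm\"uller space whose translation lengths are volumes of mapping tori.
\item Horbez \cite{Ho}, Mathieu--Sisto \cite{MS} and Choi \cite{Ch} proved Central Limit Theorems for Teichm\"uller and word distances. A comparison up to multiplicative constants is too coarse to transfer such a theorem to the volume.
\end{itemize}

We follow the strategy used by Fern\'os, L\'ecureux and Math\'eus \cite{FLM} for CAT(0) cubical complexes. They observe the walk simultaneously on the complex and on a hyperbolic graph attached to it, the contact graph. Linear progress in the graph, with exponential tails, controls Gromov products in the complex. This allows them to center the Busemann cocycle by the integral formula of Benoist and Quint \cite{BQ}.

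Here the curve graph $\CC$ replaces the contact graph, and the renormalized volume $V(X,Y)$ of the quasi-Fuchsian manifold with conformal boundaries $X,Y$ replaces the distance. In \cite{FLM} the passage from the graph to the complex rests on strongly separated hyperplanes. Our substitute is the following estimate on the Teichm\"uller space $\T$.

\begin{theorem}\label{decay}
There is $c>0$ such that for every $R$ there is $C_R$ with the following property. If $d_\T(X,X')\leq R$ and $d_\T(Y,Y')\leq R$, then
\[
|V(X,Y)-V(X',Y)-V(X,Y')+V(X',Y')|\leq C_R\,e^{-c\,d_\CC(X,Y)}.
\]
\end{theorem}

This is a form of the geometric inflexibility of McMullen \cite{Mc} and Brock--Bromberg \cite{BB1}. The mechanism of the proof, an energy identity going back to Hodgson and Kerckhoff \cite{HK1}, is the one used in \cite{BB1}. We give a direct argument, which needs no bound on the injectivity radius.

For Heegaard splittings we drill out two pants decompositions, as Feller, Sisto and Viaggi do in \cite{FSV}. We then use the randomness of the twisting around these curves to make the filling slopes long. Measures of infinite support are not treated here.

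\section{Background}

The letters $C,c$ denote positive constants which may change from line to line. They depend only on $S$ in Section~\ref{sec:ren}, and later also on $\mu$ and on the basepoints.

By Masur and Minsky \cite{MM}, the curve graph $\CC$ is Gromov hyperbolic and its loxodromic elements are the pseudo-Anosov classes. By Thurston's theorem, these are exactly the classes with hyperbolic mapping torus. A subgroup is \emph{nonelementary} if it contains two of them with disjoint fixed point sets in $\partial\CC$.

For $X,Y$ in $\T$, let $d_\CC(X,Y)$ be the distance in $\CC$ between their sets of systoles. This function is $G$-invariant, and coarsely Lipschitz in each variable for the Teichm\"uller distance $d_\T$ \cite{MM}. Fix $o\in\T$ and a vertex $\alpha$ of $\CC$, and put $\|g\|=d_\CC(\alpha,g\alpha)$. Then $\|g\|-d_\CC(o,go)$ is bounded.

Let $Q(X,Y)=\Hy/\Gamma$ be the quasi-Fuchsian manifold whose domain of discontinuity $\Omega_+\sqcup\Omega_-$ satisfies $\Omega_+/\Gamma=X$ and $\Omega_-/\Gamma=\overline Y$. Its convex core is bounded by two surfaces $\partial_+,\partial_-$, which coincide in the Fuchsian case. Their intrinsic metrics are hyperbolic. Let $D(X,Y)$ be the distance between them, and $V_C(X,Y)$ the volume of the core.

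\begin{theorem}[{\cite[\S7]{BB1}, \cite{Br}}]\label{thm:depth}
Both $D(X,Y)$ and $V_C(X,Y)$ are at least $c\,d_\CC(X,Y)-C$.
\end{theorem}

We use the following properties of the renormalized volume. The first comes from \cite{TT,KS}, the second from \cite{Sc,KM}, and the third from \cite{BB2,KM}.

\begin{theorem}\label{thm:ren}
The renormalized volume $V$ is a smooth function on $\T\times\T$, invariant under the diagonal action of $G$ and normalized by $V(X,X)=0$.
\begin{enumerate}
\item Its derivative along a variation of $X$, given by a $\Gamma$-invariant Beltrami differential $\beta$ on $\Omega_+$, is $c_0\operatorname{Re}\int_{\Omega_+/\Gamma}q\beta\,dA$. Here $q$ is the Schwarzian derivative of a Riemann map from $\Omega_+$ to the disc, $dA$ is Lebesgue measure, and $c_0$ is universal.
\item The difference $V-V_C$ is bounded, and $|V(X,Y)|\leq Cd_\T(X,Y)$.
\item If $\varphi$ is pseudo-Anosov, then $V(o,\varphi^No)/N\to\vol(M_\varphi)$.
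\end{enumerate}
\end{theorem}

The remaining facts concern Heegaard splittings. Let $\DD\subset\CC$ be the set of curves bounding discs in $H$. The two handlebodies of $N_\varphi$ then have disc sets $\DD$ and $\varphi\DD$. For pants decompositions $P,P'$ of $S$, set
\[
W(P,P')=(S\times[0,1])\setminus(P\times\{0\}\cup P'\times\{1\}),\qquad H(P)=H\setminus P.
\]

\begin{proposition}\label{prop:pared}
If $P$ and $P'$ share no curve, then $W(P,P')$ has a complete hyperbolic metric of finite volume with totally geodesic boundary. The same is true of $H(P)$ if $d_\CC(P,\DD)\geq3$.
\end{proposition}

These are standard cases of Thurston's hyperbolization theorem for acylindrical pared manifolds \cite{Mo}; see also \cite{FSV}. For $H(P)$, the point is that the boundary of an essential disc or annulus of $H$ lies within distance $1$ of $\DD$, so it cannot be disjoint from $P$.

The \emph{normalized length} of a slope on a cusp torus is its length in the flat metric rescaled to have area one.

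\begin{theorem}[{Hodgson--Kerckhoff \cite[\S5]{HK2}}]\label{thm:HK}
There is a universal $L_0$ with the following property. Fill the cusps of an orientable hyperbolic 3-manifold of finite volume along slopes whose normalized lengths satisfy $\sum_iL_i^{-2}\leq L_0^{-2}$. Then the filled manifold is hyperbolic, and the volume changes by at most $1$.
\end{theorem}

\section{Renormalized volume}\label{sec:ren}

\subsection{The mixed derivative}

Fix $Q=Q(X,Y)=\Hy/\Gamma$, with $\infty$ in the limit set. For bounded $\Gamma$-invariant Beltrami differentials $\beta_\pm$ supported on $\Omega_\pm$, put
\[
K(\beta_+,\beta_-)=\int_{\Omega_+/\Gamma}\int_{\Omega_-}\frac{\beta_+(\xi)\,\beta_-(\eta)}{(\eta-\xi)^4}\,dA(\eta)\,dA(\xi).
\]
The next formula is classical.

\begin{lemma}\label{lem:hess}
Let $X_s,Y_t$ be smooth paths through $X,Y$ with velocities represented by $\beta_+,\beta_-$. Then $\partial_s\partial_tV(X_s,Y_t)|_{s=t=0}=\frac{6c_0}{\pi}\operatorname{Re}K(\beta_+,\beta_-)$.
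\end{lemma}

\begin{proof}
We may assume that $Q(X,Y_t)$ is obtained by conjugating $\Gamma$ by a quasiconformal map $w_t$ with Beltrami coefficient $t\beta_-$. This map is conformal on $\Omega_+$. By the chain rule for the Schwarzian derivative $\mathcal S$, the quadratic differential of Theorem~\ref{thm:ren}(1) for $Q(X,Y_t)$ pulls back under $w_t$ to $q-\mathcal S(w_t)$. The Ahlfors--Bers variational formula gives
\[
\frac{d}{dt}\Big|_{t=0}\mathcal S(w_t)(\xi)=-\frac6\pi\int_{\Omega_-}\frac{\beta_-(\eta)}{(\eta-\xi)^4}\,dA(\eta)\qquad(\xi\in\Omega_+).
\]
Integrating against $\beta_+$ proves the lemma.
\end{proof}

We will express $K$ as an integral over $Q$. On an oriented Riemannian 3-manifold, regard a complex 2-tensor $a$ as a 1-form with values in the complexified cotangent bundle. Define
\[
\curl a=*d^\nabla a,\qquad a\wedge b=\sum_l a(\cdot,e_l)\wedge b(\cdot,e_l),
\]
where $(e_l)$ is an orthonormal frame. Let $\langle\ ,\ \rangle$ be the complex bilinear extension of the metric and $|\ |$ the Hermitian norm. Then
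\begin{equation}\label{eq:wedge}
d(a\wedge b)=\big(\langle\curl a,b\rangle-\langle a,\curl b\rangle\big)\,d\!\vol,
\end{equation}
and $|d\chi\wedge a\wedge b|\leq|d\chi|\,|a|\,|b|$ for every real function $\chi$.

Use coordinates $(z,y)\in\C\times(0,\infty)$ on $\Hy$. For $\xi\in\C$ let $\iota_\xi$ be the isometry extending $z\mapsto1/(z-\xi)$, and set
\[
\theta_\infty=dz\otimes dz,\qquad\theta_\xi=\iota_\xi^*\theta_\infty.
\]

\begin{lemma}\label{lem:theta}
These tensors have the following properties.
\begin{enumerate}
\item $\curl\theta_\xi=-i\theta_\xi$.
\item At each point of $\Hy$, the measure $|\theta_\xi|\,dA(\xi)$ is $2\pi$ times the visual probability measure.
\item If $\gamma$ is a M\"obius map with $\gamma\xi\neq\infty$, then $\gamma^*\theta_{\gamma\xi}=\gamma'(\xi)^{-2}\theta_\xi$.
\item There is a universal $c_1\neq0$ such that, for every bounded Lipschitz function $\chi$ on $\Hy$ equal to $1$ near $\xi$ and to $0$ near $\eta$,
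\[
\int_{\Hy}d\chi\wedge\theta_\xi\wedge\theta_\eta=\frac{c_1}{(\eta-\xi)^4}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\nabla dz=(dz\otimes dy+dy\otimes dz)/y$, so $d^\nabla\theta_\infty=-(dz\wedge dy/y)\otimes dz$. Since $*(dz\wedge dy/y)=i\,dz$, item (1) follows. We have $|\theta_\infty|=2y^2$, hence $|\theta_\xi|=2y^2/(|z-\xi|^2+y^2)^2$, which gives (2). The map $\iota_{\gamma\xi}\circ\gamma\circ\iota_\xi^{-1}$ is affine with linear part $1/\gamma'(\xi)$, which gives (3).

For (4), move $(\xi,\eta)$ to $(\infty,0)$ by $\iota_\xi$ followed by a translation. By (3) this produces the factor $\iota_\xi'(\eta)^2=(\eta-\xi)^{-4}$. It remains to treat $\omega=\theta_\infty\wedge\theta_0$, which is closed by (1) and \eqref{eq:wedge}.

Put $\rho^2=|z|^2+y^2$. The difference of two admissible functions $\chi$ is supported in a shell $\rho_1\leq\rho\leq\rho_2$. On this shell $|\omega|=O(y^4)$, while the horizontal slice at height $y$ has area $O(y^{-2})$. By Stokes' theorem, the integral in (4) therefore does not depend on $\chi$. Up to a universal sign it is the integral of $\omega$ over the hemisphere $\rho=1$.

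Now $\theta_0=dw\otimes dw$ with $w=\bar z/\rho^2$, so $\omega=\langle dz,dw\rangle\,dz\wedge dw$. On the hemisphere we have $\langle dz,dw\rangle=y^2(2-2|z|^2)=2y^4$, and $dw$ restricts to $d\bar z$. The integral is thus
\[
\int_{|z|<1}2(1-|z|^2)^2\,dz\wedge d\bar z=-\frac{4\pi i}3\neq0.\qedhere
\]
\end{proof}

Define the visual extensions $u_\pm=\int\beta_\pm(\xi)\,\theta_\xi\,dA(\xi)$. They are smooth and, by Lemma~\ref{lem:theta}(3), $\Gamma$-invariant, so we view them on $Q$. They satisfy
\begin{equation}\label{eq:u}
\curl u_\pm=-iu_\pm,\qquad|u_\pm|\leq2\pi\|\beta_\pm\|_\infty.
\end{equation}
Let $E_\pm\subset Q$ be the closed end bounded by $\partial_\pm$ and facing $\Omega_\pm$. Set $\chi=\min(1,\dist(\cdot,E_-))$. Then $d\chi$ has compact support, and the lift of $\chi$ equals $1$ near each point of $\Omega_+$ and $0$ near each point of $\Omega_-$.

Write $u_+$ as the sum of the $\Gamma$-translates of the contribution of one fundamental domain in $\Omega_+$. Unfolding and applying Lemma~\ref{lem:theta}(4) gives
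\begin{equation}\label{eq:flux}
\int_Qd\chi\wedge u_+\wedge u_-=c_1K(\beta_+,\beta_-).
\end{equation}
Fubini's theorem applies here, because by Lemma~\ref{lem:theta}(2) the triple integral of the norms is at most $4\pi^2\|\beta_+\|_\infty\|\beta_-\|_\infty\int_Q|d\chi|$.

\subsection{Comparing with the curve graph}

\begin{proposition}\label{prop:K}
With $D=D(X,Y)$, we have
\[
|K(\beta_+,\beta_-)|\leq Ce^{-D/2}\|\beta_+\|_\infty\|\beta_-\|_\infty.
\]
\end{proposition}

\begin{proof}
We may assume $\|\beta_\pm\|_\infty\leq1$.

\medskip
\textbf{Collars have bounded volume.} Let $U_\pm$ be the closed $1$-neighborhood of $\partial_\pm$. For $x\in Q$, let $a(x)$ be the area of the part of the preimage of $\partial_\pm$ lying in the ball of radius $2$ about a lift of $x$. This preimage is intrinsically a hyperbolic plane. So for $x\in U_\pm$, the number $a(x)$ is at least the area of a hyperbolic disc of radius $1$. By unfolding, $\int_Qa$ is the area of $\partial_\pm$ times the volume of a ball of radius $2$ in $\Hy$. Hence $\vol(U_\pm)\leq C$.

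\medskip
\textbf{The tensor $u_+$ is square integrable off $E_+$.} The core is compact. Consider a lift of a point of $E_-$ at distance $r$ from the core. A support plane of the convex hull, at distance $r$ from it, separates it from $\Omega_+$. By Lemma~\ref{lem:theta}(2), $|u_+|\leq Ce^{-2r}$ at this point. The $r$-neighborhood of the core has volume $O(e^{2r})$, so $\int_{Q\setminus E_+}|u_+|^2<\infty$.

\medskip
\textbf{Exponential decay.} By \eqref{eq:wedge} and \eqref{eq:u},
\[
d(u_+\wedge\bar u_+)=-2i\,|u_+|^2\,d\!\vol.
\]
Let $t=\dist(\cdot,E_+)$. Define a bounded Lipschitz function $\phi$ by
\[
\phi=e^{\min(t,D)/2}\ \text{ off }E_+,\qquad\phi=\max\big(0,1-\dist(\cdot,\partial_+)\big)\ \text{ on }E_+.
\]
Apply Stokes' theorem to $\phi^2u_+\wedge\bar u_+$. This is justified by inserting $1$-Lipschitz cutoffs far out in $E_-$ and using the previous step. We obtain
\[
\int_Q\phi^2|u_+|^2\leq\int_Q\phi\,|d\phi|\,|u_+|^2\leq\frac12\int_{Q\setminus E_+}\phi^2|u_+|^2+\int_{U_+}|u_+|^2 .
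\]
The last term is at most $C$, and therefore
\begin{equation}\label{eq:energy}
\int_{Q\setminus E_+}e^{\min(t,D)}|u_+|^2\leq C.
\end{equation}

If $D>1$, then $U_-$ is disjoint from $E_+$ and $t\geq D-1$ on $U_-$. So \eqref{eq:energy} gives $\int_{U_-}|u_+|^2\leq Ce^{-D}$. If $D\leq1$, the same bound follows from \eqref{eq:u}. We also have $\int_{U_-}|u_-|^2\leq C$, and $d\chi$ is supported in $U_-$. The Cauchy--Schwarz inequality in \eqref{eq:flux} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{decay}]
Join $X$ to $X'$ and $Y$ to $Y'$ by unit speed Teichm\"uller geodesics $X_s$ and $Y_t$. Their velocities are represented by uniformly bounded Beltrami differentials. The expression to be estimated is the absolute value of $\iint\partial_s\partial_tV(X_s,Y_t)\,ds\,dt$. By Lemma~\ref{lem:hess}, Proposition~\ref{prop:K} and Theorem~\ref{thm:depth}, the integrand is at most $Ce^{-c\,d_\CC(X_s,Y_t)}$ in absolute value. Finally, $d_\CC(X_s,Y_t)\geq d_\CC(X,Y)-C(R+1)$.
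\end{proof}

\section{Random walks}

For the rest of the paper $\mu$ satisfies the hypothesis of Theorem~\ref{main}. A \emph{word} is a finite sequence of elements of $\Supp(\mu)$, and we use the same letter for a word and its product. A \emph{subword} consists of consecutive letters. We write $w^\infty$ for the infinite periodic word $ww\cdots$.

\subsection{The random walk on the curve graph}

\begin{theorem}\label{thm:speed}
There is $\ell>0$ such that, for every $\varepsilon>0$, the probability that $\big|\|Z_n\|-\ell n\big|>\varepsilon n$ decays exponentially in $n$.
\end{theorem}

For deviations below $\ell n$ this is Gou\"ezel's theorem on nonelementary random walks on hyperbolic spaces \cite{Go}. Deviations above $\ell n$ are handled by subadditivity and Hoeffding's inequality, applied to blocks of a large fixed number of steps.

Mapping tori require a periodic version of this estimate.

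\begin{lemma}\label{lem:periodic}
With probability at least $1-Ce^{-cn}$, every subword $w$ of $(g_1\cdots g_n)^\infty$ with $k\geq n/4$ letters satisfies $\|w\|\geq\ell k/2$. In that case $Z_n$ is pseudo-Anosov.
\end{lemma}

\begin{proof}
We may assume that $n$ is large. A subword with $k\leq n$ letters has the law of $Z_k$. By Theorem~\ref{thm:speed} and a union bound, we may assume that $\big|\|w\|-\ell k\big|\leq\ell k/100$ for all subwords with $n/4\leq k\leq n$.

Cut a longer subword into pieces with between $n/4$ and $n/2$ letters, and consider the resulting chain of points in $\CC$. Two consecutive pieces have at most $n$ letters in total. So the Gromov product at each cut point is at most $B=\ell n/100$.

If $\delta$ is a hyperbolicity constant of $\CC$, the links of the chain are longer than $2B+2\delta$. By the usual local-to-global principle, the distance between the endpoints is at least the sum of the lengths of the links, minus $2B+2\delta$ for each link. This is at least $\ell k/2$. Applied to the powers of $Z_n$, the bound shows that $Z_n$ is loxodromic.
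\end{proof}

\subsection{The random walk on Teichm\"uller space}

For a word $w$, put $F(w)=V(o,wo)$. This depends only on the product of $w$, and vanishes on the empty word. Define $\kappa(s)=F(s)$ for a single letter $s$, and for $k\geq2$ define
\begin{multline*}
\kappa(s_1\cdots s_k)=F(s_1\cdots s_k)-F(s_2\cdots s_k)\\-F(s_1\cdots s_{k-1})+F(s_2\cdots s_{k-1}).
\end{multline*}
Telescoping in both indices gives
\begin{equation}\label{eq:sum}
F(s_1\cdots s_n)=\sum_{1\leq i\leq j\leq n}\kappa(s_i\cdots s_j).
\end{equation}
Apply Theorem~\ref{decay} with $X=o$, $X'=s_1o$, $Y=s_1\cdots s_ko$ and $Y'=s_1\cdots s_{k-1}o$. Since $\Supp(\mu)$ is finite, we get
\begin{equation}\label{eq:kappa}
|\kappa(w)|\leq Ce^{-c\|w\|}.
\end{equation}
Together with Theorem~\ref{thm:speed}, this shows that for every $p<\infty$ there are $C_p,c_p>0$ with
\begin{equation}\label{eq:Lp}
\|\kappa(g_1\cdots g_k)\|_{L^p}\leq C_pe^{-c_pk}.
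\end{equation}

\begin{lemma}\label{lem:torus}
Let $w$ be a word with $n$ letters whose product is pseudo-Anosov. Let $w[i,k]$ be the subword of $w^\infty$ with $k$ letters starting at position $i$. Then
\[
\vol(M_w)=\sum_{i=1}^n\sum_{k\geq1}\kappa(w[i,k]).
\]
\end{lemma}

\begin{proof}
Since $w$ is loxodromic on $\CC$, the numbers $\|w[i,k]\|$ grow linearly in $k$. The series therefore converges absolutely by \eqref{eq:kappa}. By \eqref{eq:sum}, the ratio $F(w^N)/N$ is the same series with each term multiplied by a number in $[0,1]$ that tends to $1$ as $N\to\infty$. Now use dominated convergence and Theorem~\ref{thm:ren}(3).
\end{proof}

For $w=g_1\cdots g_n$, define the truncated cyclic sum
\[
\Sigma_n=\sum_{i=1}^n\sum_{k\leq n/3}\kappa(w[i,k]).
\]

\begin{proposition}\label{prop:compare}
For every $p<\infty$, the $L^p$ norm of $\vol(M_{Z_n})-\Sigma_n$ decays exponentially in $n$, and the $L^p$ norm of $\Sigma_n-F(Z_n)$ is bounded.
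\end{proposition}

\begin{proof}
On the event of Lemma~\ref{lem:periodic}, Lemma~\ref{lem:torus} and \eqref{eq:kappa} give $|\vol(M_{Z_n})-\Sigma_n|\leq Cne^{-cn}$. The complementary event has exponentially small probability. On it, $|\Sigma_n|\leq Cn^2$ by \eqref{eq:kappa}, and $\vol(M_{Z_n})\leq Cn$ by Theorem~\ref{thm:ren}(2) and (3). This proves the first claim.

By \eqref{eq:sum}, the difference $\Sigma_n-F(Z_n)$ has two kinds of terms. For each $k\leq n/3$ there are $k-1$ subwords which wrap around the end of $w$. For each $n/3<k\leq n$ there are at most $n\leq3k$ subwords of $w$ itself. Each of these has the law of $g_1\cdots g_k$, so the second claim follows from \eqref{eq:Lp}.
\end{proof}

\section{Proof of the Central Limit Theorem}

We first reduce Heegaard splittings to mapping tori. We then center the cocycle attached to $V$, and finally show that the variance is positive.

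\subsection{Some geometric estimates}

Fix a pants decomposition $P$, with $m$ curves. For $t\in\Z^m$, let $T^t$ be the multitwist about $P$ with exponents $t$.

\begin{lemma}\label{lem:drill}
There is a constant $L$, depending only on $S$, with the following property. Let $A_1,A_2,A_3\in G$ satisfy
\begin{enumerate}
\item[(a)] $d_\CC(A_1P,\DD)\geq3$ and $d_\CC(A_3^{-1}P,\DD)\geq3$;
\item[(b)] $A_3A_1P$ shares no curve with $P$;
\item[(c)] $A_2P$ shares no curve with $P$.
\end{enumerate}
Put $\varphi=A_1T^sA_2T^tA_3$. For each of the $2m$ coordinates of $(s,t)$ there is a set of at most $L$ integers, depending only on the $A_i$, such that if every coordinate avoids its set, then $M_\varphi$ and $N_\varphi$ are hyperbolic and
\[
|\vol(N_\varphi)-\vol(M_\varphi)|\leq B(A_1,A_3).
\]
The number $B(A_1,A_3)$ does not depend on $A_2$, $s$ or $t$.
\end{lemma}

\begin{proof}
Put $A=A_1A_2A_3$. Each of $N_A$ and $M_A$ contains a product region $S\times[0,1]$. Remove from it the link $A_1P\times\{1/3\}\cup A_1A_2P\times\{2/3\}$, and call the resulting manifolds $N^\circ$ and $M^\circ$.

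Cutting along the two level surfaces splits $N^\circ$ into copies of $H(A_1P)$, $W(P,A_2P)$ and $H(A_3^{-1}P)$. It splits $M^\circ$ into copies of $W(P,A_2P)$ and $W(P,A_3A_1P)$. By Proposition~\ref{prop:pared}, all these pieces are hyperbolic, with boundaries made of totally geodesic thrice-punctured spheres. Every homeomorphism between such spheres is isotopic to an isometry, so the metrics can be glued (compare \cite{Ad}). The result is complete, since the cusp cross-sections on which the pants curves have a given small length match up. Thus $N^\circ$ and $M^\circ$ are hyperbolic, and
\[
\vol(N^\circ)-\vol(M^\circ)=\vol H(A_1P)+\vol H(A_3^{-1}P)-\vol W(P,A_3A_1P).
\]
The right side does not involve $A_2$.

We can write
\[
\varphi=(A_1T^sA_1^{-1})\,\big(A_1A_2T^t(A_1A_2)^{-1}\big)\,A .
\]
Regluing a level surface by a power of a Dehn twist is a Dehn surgery on the twisting curve. So $N_\varphi$ and $M_\varphi$ are Dehn fillings of $N^\circ$ and $M^\circ$. At each cusp the slope is $\mathfrak m+j\mathfrak l$. Here $\mathfrak m$ is the meridian, $\mathfrak l$ is the suitably oriented longitude lying in the level surface, and $j$ is the corresponding coordinate of $(s,t)$.

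On a flat torus of area one, the slopes with parameters $j$ and $j'$ span a parallelogram of area $|j-j'|$. The product of their lengths is therefore at least $|j-j'|$. Hence at most $2mL_0^2+1$ values of $j$ give a normalized length less than $\sqrt{2m}\,L_0$. Exclude these values for both $N^\circ$ and $M^\circ$. For all other choices, Theorem~\ref{thm:HK} applies to both fillings, and each volume changes by at most $1$.
\end{proof}

\begin{proposition}\label{prop:heegaard}
If $\Supp(\mu)$ generates $G$ as a semigroup, then the sequence $\vol(N_{Z_n})-\vol(M_{Z_n})$ is tight.
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$ and an integer $J\geq2mL/\varepsilon$. Choose $r\geq1$ such that the identity is a word with $r$ letters. The $r$-th power of any element is a word whose length is a multiple of $r$. Padding with the identity, we find $b$ such that all the multitwists $T^{rt}$, for $t\in\{1,\dots,J\}^m$, lie in $\Supp(\mu^{*b})$. Let $\upsilon$ be the uniform measure on these multitwists, and write
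\[
\mu^{*b}=p\,\upsilon+(1-p)\,\mu'
\]
with $0<p<1$ and $\mu'$ a probability measure. The product of a block of $b$ steps can then be sampled by marking the block with probability $p$, and drawing from $\upsilon$ if it is marked and from $\mu'$ otherwise.

Let $R$ be a large integer. Starting after step $R$, examine consecutive blocks of $b$ steps until a marked one appears. Do the same backwards, starting before the last $R$ steps. With probability tending to one as $n\to\infty$, the two searches stop in the first and last thirds of the walk. They give a factorization
\[
Z_n=A_1T^sA_2T^tA_3,\qquad A_1=Z_RA_1',\qquad A_3=A_3'Z_R',
\]
where $Z_R'$ is the product of the last $R$ steps. Each of $A_1',A_3'$ is a product of a geometric number of blocks of law $\mu'$. So they are tight, with bounds that do not depend on $R$. Given the positions of the two marked blocks and given $A_1,A_2,A_3$, the multitwists $T^s$ and $T^t$ are independent with law $\upsilon$.

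Maher \cite{Ma} proved that $d_\CC(\DD,Z_R\DD)\to\infty$ in probability as $R\to\infty$. It follows that $d_\CC(Z_RP,\DD)$ and $d_\CC((Z_R')^{-1}P,\DD)$ tend to infinity in probability. So does $\|Z_R'Z_R\|$, by Theorem~\ref{thm:speed}. We can therefore fix $R$ such that conditions (a) and (b) of Lemma~\ref{lem:drill} hold with probability at least $1-\varepsilon$ for all large $n$.

For this $R$, the elements $A_1,A_3,T^s,T^t$ are tight, while $\|Z_n\|\to\infty$ in probability. Hence (c) holds with probability tending to one. Given the $A_i$, some coordinate of $(s,t)$ takes an excluded value with probability at most $2mL/J\leq\varepsilon$. Finally, $(A_1,A_3)$ lies in a fixed finite set with probability at least $1-\varepsilon$.

By Lemma~\ref{lem:drill}, for all large $n$ the difference of the volumes is bounded by a constant independent of $n$, with probability at least $1-4\varepsilon$.
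\end{proof}

\subsection{Central Limit Theorem}

Extend the increments to an independent family $(g_i)_{i\in\Z}$, and let $\mathcal F_n$ be the $\sigma$-algebra generated by $(g_i)_{i\leq n}$. Put $\kappa_{i,j}=\kappa(g_i\cdots g_j)$ for $i\leq j$, and define
\[
f_n=\sum_{i\leq n}\kappa_{i,n},\qquad\Psi_n=\sum_{i\leq n<j}\kappa_{i,j},\qquad v=\sum_{k\geq1}\E\,\kappa_{1,k}.
\]
By \eqref{eq:Lp}, the first two series converge absolutely in every $L^p$ with $p<\infty$, and the third converges absolutely.

If one thinks of $V$ as a distance, then $f_n$ is the Busemann cocycle at the backward limit of the walk. Likewise $-\Psi_n/2$ is the Gromov product of the backward and forward limits, seen from time $n$. The correction of \cite{BQ,FLM} is obtained by integrating this product over one of the two limits:
\[
\psi_n=\E(\Psi_n\mid\mathcal F_n),\qquad\Delta_n=f_n+\psi_n-\psi_{n-1}-v.
\]

\begin{lemma}\label{lem:center}
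The sequence $(\Delta_n)$ is a stationary ergodic sequence of martingale differences, lying in every $L^p$ with $p<\infty$. Both $F(Z_n)$ and $\vol(M_{Z_n})$ differ from $nv+\Delta_1+\dots+\Delta_n$ by sequences which are bounded in every such $L^p$. Moreover $v>0$.
\end{lemma}

\begin{proof}
The sequence $(\Delta_n)$ is a factor of the Bernoulli shift, and $\Delta_n$ is $\mathcal F_n$-measurable. We have
\[
f_n+\Psi_n=\sum_{i\leq n\leq j}\kappa_{i,j}=\Psi_{n-1}+\sum_{j\geq n}\kappa_{n,j}.
\]
The last sum is independent of $\mathcal F_{n-1}$ and has mean $v$. Conditioning on $\mathcal F_{n-1}$ gives $\E(\Delta_n\mid\mathcal F_{n-1})=0$.

By \eqref{eq:sum},
\[
F(Z_n)=nv+\sum_{j=1}^n\Delta_j+\psi_0-\psi_n-\sum_{i\leq0<j\leq n}\kappa_{i,j}.
\]
The last three terms are bounded in $L^p$ by \eqref{eq:Lp}. Proposition~\ref{prop:compare} gives the same statement for $\vol(M_{Z_n})$. Finally, $F(Z_n)\geq c\|Z_n\|-C$ by Theorems~\ref{thm:depth} and~\ref{thm:ren}(2), so that $v\geq c\ell>0$.
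\end{proof}

\begin{theorem}\label{thm:gauss}
Let $\sigma^2=\E\Delta_1^2$. The assertions of Theorem~\ref{main}(1) hold with this value of $\sigma\geq0$.
\end{theorem}

\begin{proof}
Stationary ergodic square integrable martingale differences satisfy the Central Limit Theorem \cite{Bi} and the law of the iterated logarithm \cite{St}. The remainder in Lemma~\ref{lem:center} is bounded in $L^4$, hence is $o(\sqrt n)$ almost surely by the Borel--Cantelli lemma. Both limit theorems therefore hold for $\vol(M_{Z_n})$. The same lemma shows that $\Var\vol(M_{Z_n})/n\to\sigma^2$.

By Proposition~\ref{prop:compare}, it is enough to prove the two moment estimates for $\Sigma_n$. First, by \eqref{eq:Lp},
\[
\E\Sigma_n=n\sum_{k\leq n/3}\E\,\kappa_{1,k}=nv+O(e^{-cn}).
\]
Next, consider two cyclic subwords with at most $n/3$ letters each. If they do not overlap, they are independent. If they do, they have the same joint law as the corresponding subwords of $(g_i)_{i\in\Z}$. Hence
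\[
\Var\Sigma_n=n\sum_{k,k'\leq n/3}\ \sum_{i=2-k'}^{k}\Cov(\kappa_{1,k},\kappa_{i,i+k'-1}).
\]
By \eqref{eq:Lp}, the sum converges exponentially fast as $n\to\infty$. Its limit must be $\sigma^2$.
\end{proof}

\subsection{Non-degeneracy of the limit law}

As in \cite{FLM}, positivity of the variance comes from the fact that the identity is a nonempty word. We exploit this by counting idle steps, an argument also used in \cite{MS}.

\begin{proposition}\label{prop:nondeg}
We have $\sigma>0$.
\end{proposition}

\begin{proof}
Suppose that $\sigma=0$. Then $\Delta_n=0$ almost surely. By Lemma~\ref{lem:center} there is $B$ such that
\begin{equation}\label{eq:tight}
\Ps\big(|F(Z_n)-nv|\leq B\big)\geq3/4\qquad\text{for all }n.
\end{equation}
The semigroup generated by $\Supp(\mu)$ is a group, so for some $r\geq1$ we can write $\mu^{*r}=p\,\delta_e+(1-p)\mu''$, with $0<p<1$ and $\mu''$ a probability measure. The law of $Z_{rn}$ is then the average of $(\mu'')^{*j}$, where $j$ is binomial with parameters $n$ and $1-p$.

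Fix $k\geq1$. The total variation distance between the binomial laws with $n$ and $n+k$ trials tends to $0$ as $n\to\infty$. The same is therefore true of the laws of $Z_{rn}$ and $Z_{r(n+k)}$. Since $F$ is a function on $G$, it follows from \eqref{eq:tight} that for large $n$ the intervals of radius $B$ about $rnv$ and $r(n+k)v$ meet. Thus $rkv\leq2B$ for every $k$, which contradicts $v>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Lemma~\ref{lem:center} and Proposition~\ref{prop:nondeg} give $v>0$ and $\sigma>0$. Part (1) is then Theorem~\ref{thm:gauss}. In part (2), tightness is Proposition~\ref{prop:heegaard}. It implies that $(\vol(N_{Z_n})-\vol(M_{Z_n}))/\sqrt n$ tends to $0$ in probability, so the two normalized volumes have the same limit law.
\end{proof}

\end{document}
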